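\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Non-unique tangent maps at infinity of a harmonic map into a real analytic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth harmonic map from $\mathbb R^6$ into a closed real analytic manifold is constructed which has bounded normalized energy and a whole interval of tangent maps at infinity.
\end{abstract}

\section{Introduction}

Let $u:\mathbb R^m\to N$ be a harmonic map into a closed manifold with bounded normalized energy $R^{2-m}\int_{B_R}|du|^2$. The weak limits of $u(R_i\,\cdot)$ as $R_i\to\infty$ are its tangent maps at infinity. Simon \cite{Simon83,Simon85} proved that the tangent map is unique, at infinity as well as at a singular point, if $N$ is real analytic and one sequence converges smoothly away from the origin. White \cite{White} showed that uniqueness can fail for $C^\infty$ targets. In analytic problems the convergence can be very slow \cite{AdamsSimon,Chen,ChenLien,GulliverWhite}, but the limit is unique in all of these examples.

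This leaves the question whether analyticity of the target still gives uniqueness when the tangent maps have singular links. See \cite{Hardt} for background. There are positive results at almost every point of the singular set \cite{Simon95}, and for particular cylindrical cones in the parallel problem for minimal hypersurfaces \cite{FTW,Szekelyhidi}. Sz\'ekelyhidi \cite{Szekelyhidi} points out that Simon's use of analyticity breaks down at a singular link. To my knowledge, no counterexample with an analytic target was known, either at a point or at infinity. This paper gives one at infinity.

The method is the one which Chen \cite{Chen}, following Adams and Simon \cite{AdamsSimon}, used for G$_2$ metrics. One inverts the linearized operator perpendicular to the deformation space of the link, and lets the obstruction term move the link slowly as $t=\ln\rho$ varies, where $\rho$ is the radius. Two problems have to be solved before this can produce non-uniqueness.

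First, near a smooth link the obstruction term is an analytic gradient, so the motion converges. Therefore a degenerating family of links is needed. The target will be built from a blow-up, so that the scale $\delta$ of the degeneration is a function on the target. The force which drives $\delta$ to $0$ can then be made as small as any power of $\delta$.

Second, infinitely many eigenvalues of the Jacobi operator cross zero as $\delta\to0$, so the deformation space changes with $t$. The crossings come from the failure of a Hardy inequality, as for the equator map \cite{BizonChmaj,JagerKaul}. They are also the source of the example. At each crossing the new Jacobi field can be excited so that it balances the force on $\delta$ for as long as one wishes. Meanwhile it pushes another parameter $\theta$ of the link through a fixed distance, in a direction which alternates from one crossing to the next.

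The construction has three steps:

(1) Invert the linearized operator modulo the changing deformation space, losing only a fixed power of $\delta$. This is Section 3.

(2) Compute the obstruction term. This is Section 4.

(3) Find a solution of the reduced equation which waits at every crossing. This is Section 5.

Section 6 combines them to prove the main theorem. Write $\mathbb R^6=\mathbb C^2\times\mathbb C\ni(x,y)$.

\begin{theorem}\label{Main}
There exist a closed real analytic Riemannian manifold $N$ of dimension $11$, a smooth harmonic map $u:\mathbb R^6\to N$, and pairwise distinct maps $u_\theta$, $\theta\in[\pi/3,2\pi/3]$, homogeneous of degree zero, with the following properties.

(1) $|x||du|$ is bounded. In particular, $u$ has bounded normalized energy.

(2) Every sequence $R_i\to\infty$ has a subsequence along which $u(R_i\,\cdot)$ converges to some $u_\theta$, strongly in $W^{1,2}_{\rm loc}(\mathbb R^6)$ and in $C^1_{\rm loc}(\{x\ne0\})$.

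(3) Every $u_\theta$ arises in this way.
\end{theorem}

Composing with a linear projection gives an example on $\mathbb R^m$ for every $m\ge6$. The construction depends on instability and on $t$ tending to $+\infty$. It does not decide the question for minimizing maps, or for tangent maps at a finite point.

\section{Notations and definitions}

Two large even integers $M,p$ and two small numbers $\delta_0,\varepsilon>0$ will be chosen, in this order. The constants $C_0$ and $c>0$ are independent of all four, and $C$ depends only on $M$. They may change from line to line. In the estimates, $0<\delta\le2\delta_0$ and
\[\nu=\varepsilon\delta.\]
A factor depending on $M,p$ is absorbed into $\delta^{-1}$. A factor which also depends on $\delta_0$ is absorbed into $\nu^{-1}$. Integrals over $S^5$ use the probability measure.

\medskip\noindent\textbf{The target.} Let $P$ be the unit sphere of points $w=(w_1,w_2,s)\in\mathbb C^2\times\mathbb C\times\mathbb R$. Put $s=\cos\psi$ and
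\[g_P=d\psi^2+R(\psi)^2g_{S^5},\qquad R^2=\sin^2\psi-\tfrac15\sin^4\psi.\]
This metric is real analytic, because $\sin^4\psi\,g_{S^5}$ is a polynomial tensor in $w$. Note that $|R'|\le1$.

On the flat torus $T^2\ni\eta$ let $\varpi=\sin\eta_1+i\sin\eta_2$ and $\delta=|\varpi|$. Define
\[\Phi(w,\eta)=[w_1:\varpi w_2:\varpi s]\in\mathbb{CP}^3,\]
and let $B\subset P\times T^2\times\mathbb{CP}^3$ be the closure of the graph of $\Phi$. The map $\Phi$ is undefined only where $w_1=0$ and $\varpi=0$. Near each component of this set, $(w_1/|(w_2,s)|,\varpi)\in\mathbb C^3$ and $(w_2,s)/|(w_2,s)|\in S^2$ are coordinates. In them $B$ is the product of $S^2$ with the blow-up of $\mathbb C^3$ at the origin. So $B$ is a closed real analytic submanifold of dimension $8$.

Let $\sigma=|w_1|^2+\delta^2(|w_2|^2+s^2)$. Since $|w_1|^2/\sigma$ is an analytic function of $\Phi$, the nonnegative function $\delta^2/\sigma=1-(1-\delta^2)|w_1|^2/\sigma$ is analytic on $B$. Hence so is
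\[k=\frac{\sigma^2}{(\sigma+\delta^2)(\sigma+\delta^2+\delta^4s^2)}.\]
Let $N=B\times T^3$, with angles $(\theta,z_+,z_-)$ on $T^3$, and give it the analytic metric
\begin{align*}
g&=e^{a_1}g_P+|d\eta|^2+e^{a_2}g_{FS}+d\theta^2+dz_+^2+dz_-^2,\\
a_1&=-\tfrac12\nu^p+\tfrac14\delta^M(2+\cos\theta)(\sin^2z_+-\sin^2z_-),\\
a_2&=-k(\sin^2z_++\sin^2z_-).
\end{align*}
Here $g_{FS}=|Z|^{-4}(|Z|^2|dZ|^2-|\langle dZ,Z\rangle|^2)$. Let $g_0$ be the same metric without the term $\nu^p$.

The part $N_+=\{\eta_2=0,\ 0<\eta_1<\pi/2\}$ of $N$ has coordinates $(w,\delta,\theta,z)$. The group generated by $\mathrm U(2)\times\mathrm U(1)$ and complex conjugation acts on $\mathbb R^6$ and isometrically on $N$, with conjugation sending $\eta_2$ to $-\eta_2$. All maps will be equivariant and all sections invariant. The $\eta_2$-component of an invariant vector field along a map is constant on $\mathrm U(2)\times\mathrm U(1)$-orbits and odd under conjugation, so it vanishes. Thus an equivariant harmonic map into $N_+$ is harmonic into $N$.

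An invariant vector field $\xi$ on $S^5$ is the gradient of a function of $|x|$. The first nonzero eigenvalue of $-\Delta$ on such functions is $12$. The Jacobi operator of the identity of $S^5$ is the Hodge Laplacian minus $8$ \cite{Smith}. So the Hessian of the energy satisfies
\begin{equation}\label{Identity}
\mathrm{Hess}_{\rm id}(\xi)\ge4\|\xi\|_{L^2}^2.
\end{equation}
Holomorphic maps between K\"ahler manifolds minimize the energy under compactly supported deformations \cite{Lichnerowicz}, so their Hessians are nonnegative.

\medskip\noindent\textbf{The model maps.} Let $\rho=|(x,y)|$ and $\iota(x,y)=(x,y,1)/\sqrt{1+\rho^2}\in P$. Along $\iota$ one has $\rho\partial_\rho\psi=n(\psi)$, where $n=\sin\psi\cos\psi$. Since $5R^2=n^2+4\sin^2\psi$, the equation $nn'+4n=5RR'$ holds, and this says that $\iota$ is harmonic. For constant $q=(\delta,\theta)$ let
\[u_q=(\iota,\delta,\theta,0):\mathbb R^6\to N_+.\]
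Its $\Phi$-component $[x:\delta y:\delta]$ is holomorphic. So $u_q$ is harmonic into the product of all factors, and therefore into the submanifold $B\times T^3$. For $g_0$ the exponents $a_1,a_2$ are $O(|z|^2)$, so $u_q$ is harmonic for $g_0$. Its Hessian is block diagonal with respect to $B,\theta,z_+,z_-$. The $B$-block is the sum of the Hessians of the three components $w,\eta,\Phi$. By direct calculation,
\begin{equation}\label{Density}
|d\iota|^2=\frac{6+4\rho^2}{(1+\rho^2)^2},\qquad
|d(\Phi\circ u_q)|^2=\frac{2(\sigma+\delta^2+\delta^4s^2)}{(1+\rho^2)\sigma^2}\le\frac6{|x|^2}.
\end{equation}

\medskip\noindent\textbf{The equation.} Let $\hat\rho>0$ be smooth and radial, equal to $\rho$ for $\rho\ge1$ and at most $1$ elsewhere. Put $t=\ln\hat\rho$. A section $U=(\xi,\delta,\theta,z)$ of $\iota^*TP\oplus\mathbb R^4$ represents the map $(\exp_\iota\xi,\delta,\theta,z)$. Thus $u_q$ is represented by $U_q=\delta e_1+\theta e_2$, where $e_1,e_2$ are constant sections. Pointwise norms use $g_P$, the Euclidean metric of $\mathbb R^4$, and the metric $\hat\rho^{-2}g_{\mathbb R^6}$ on the domain, which has a cylindrical end. On the end, parallel transport along meridians identifies $\iota^*TP$ with $TP|_{S^5}$.

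Let $\mathcal E(U)$ be $\hat\rho^2$ times the tension field for $g$, written in these coordinates. With $D=\partial_t^2+4\partial_t$,
\begin{equation}\label{Equation}
\mathcal E(U)=DU+\mathcal T(U)+\mathcal B(U)(U_t,U_t)+e^{-t}\mathcal R(t,U,\nabla U)\qquad(t\ge0).
\end{equation}
Here $\mathcal T(U)$ is the tension field of the map $S^5\to N_+$ represented by $U(t,\cdot)$. Both $\mathcal E$ and $\mathcal T$ are a fixed Laplacian plus a function of $(U,\nabla U)$. Since $\sigma\ge\delta^2$, these functions, $\mathcal B$ and $\mathcal R$ are bounded with three derivatives by $\delta^{-C_0}$ when $|\xi|,|\nabla U|\le1/10$. Replacing $g$ by $g_0$ changes them by $O(\nu^{p-C})$.

For the metric $g_0$, let $\mathcal L_q$ and $-J_q$ be the linearizations of $\mathcal E$ and $\mathcal T$ at $U_q$. Then $\mathcal L_q-(D-J_q)$ has first order and coefficients $O(\delta^{-C_0}e^{-t})$. The operator $J_q$ is self-adjoint for the $L^2(S^5)$ product $\langle\cdot,\cdot\rangle$ defined by $g_0$ along the link of $u_q$. Moreover $J_qe_1=J_qe_2=0$. The function $G(\delta)=\langle e_1,e_1\rangle$ satisfies $G\ge1$ and $G+|G'|\le\delta^{-C_0}$. By (\ref{Density}), the $z_\pm$-blocks of $J_q$ are
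\[H_\pm=H_\delta\pm\delta^M(2+\cos\theta),\quad H_\delta=-\Delta_{S^5}-V_\delta,\quad V_\delta=\frac2{|x|^2+\delta^2|y|^2+\delta^2}.\]

\begin{proposition}\label{Eigenvalues}
For $0<\delta\le1/2$, the eigenvalues $\kappa_1(\delta)<\kappa_2(\delta)<\dots$ of $H_\delta$ on invariant functions are simple. Let $\varphi_j$ be unit eigenfunctions depending smoothly on $\delta$.

(1) $c\delta\le\kappa_j'\le C_0\delta^{-3}$.

(2) Different eigenvalues in $[-1,1]$ differ by at least $\delta^{C_0}$. If $|\kappa_j|\le1/2$, then $|\kappa_j''|+\|\varphi_j\|_{C^2}+\|\partial_\delta\varphi_j\|_{C^2}\le\delta^{-C_0}$.

(3) For large $j$, $\kappa_j$ has exactly one zero $d_j$, and $d_j$ decreases to $0$.
\end{proposition}
\begin{proof}
With $|x|=\sin\vartheta$, the eigenvalue equation is
\[\varphi''+(3\cot\vartheta-\tan\vartheta)\varphi'+(V_\delta+\kappa)\varphi=0.\]
A regular solution is determined by $\varphi(\pi/2)$, so the eigenvalues are simple. Part (1) follows from $\kappa_j'=-\int\partial_\delta V_\delta\,\varphi_j^2$.

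Let $\varphi,\tilde\varphi$ be eigenfunctions equal to $1$ at $\pi/2$, with eigenvalues $\kappa\ne\tilde\kappa$ in $[-1,1]$. On $[\pi/4,\pi/2]$ the potential is uniformly bounded. So $\|\varphi\|_{L^2}\ge c$, and on that interval $\varphi$ and $(\varphi-\tilde\varphi)/(\kappa-\tilde\kappa)$ are bounded in $C^1$. On $[c\delta,\pi/4]$ the equation has bounded coefficients in the variable $\ln\vartheta$, so Gronwall's inequality bounds both functions by $\delta^{-C_0}$. On $[0,c\delta]$, integrate the equation twice from $0$ and use $V_\delta\le\delta^{-2}$. For small $c$ the potential term can be absorbed, and the same bound follows. By orthogonality,
\[c\le\|\varphi-\tilde\varphi\|_{L^2}\le\delta^{-C_0}|\kappa-\tilde\kappa|.\]
The rest of (2) follows from this gap, elliptic estimates and $(H_\delta-\kappa_j)\partial_\delta\varphi_j=(\partial_\delta V_\delta+\kappa_j')\varphi_j$.

As $\delta\to0$, $V_\delta$ increases to $2/|x|^2$, while the Hardy constant of $\mathbb R^4$ is $1$. So there are infinitely many invariant functions with disjoint compact supports in $\{x\ne0\}$ on which $-\Delta-2/|x|^2$ is negative. Hence each $\kappa_j$ is negative for small $\delta$. Since $\kappa_j(\delta)\to\infty$ as $j\to\infty$ for fixed $\delta$, (3) follows.
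\end{proof}

Define the \emph{windows}
\[I_j^\pm=\{\delta:|\delta^{-M}\kappa_j(\delta)\pm2|\le3/2\}.\]
For large $M$ and small $\delta$, Proposition \ref{Eigenvalues} shows that they are disjoint intervals, that $I_j^\pm$ lies within $d_j^{M-2}$ of $d_j$, and that a decreasing $\delta$ meets them in the order $I_j^-,I_j^+,I_{j+1}^-,\dots$. Choose $\delta_0$ outside all windows. For $\delta\in I_j^\pm$, let $\varphi$ be the section whose only nonzero component is $z_\pm=\varphi_j$. Its eigenvalue for $J_q$ is
\[\kappa(q)=\kappa_j(\delta)\pm\delta^M(2+\cos\theta).\]
Note that $\kappa\ge\delta^M/2$ at the upper end of the window and $\kappa\le-\delta^M/2$ at the lower end.

Let $\chi$ and $\tilde\chi$ be fixed cut-off functions of $|\delta^{-M}\kappa_j\pm2|$, dropping from $1$ to $0$ on $[1.1,1.2]$ and $[1.3,1.4]$ respectively. They are zero outside the windows. The substitute for the projection to the deformation space is
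\[\Pi_qf=\lambda_1e_1+\lambda_2e_2+\lambda_3\varphi,\quad
\lambda_1=\frac{\langle f,e_1\rangle}G,\quad\lambda_2=\langle f,e_2\rangle,\quad\lambda_3=\chi\langle f,\varphi\rangle.\]
This operator and its $q$-derivative have norm at most $\delta^{-C}$ on $L^\infty$.

\begin{proposition}\label{Gap}
The image of $1-\Pi_q$ lies in the closed span of the eigenspaces of $J_q$ whose eigenvalues have modulus at least $\delta^{M+1}$.
\end{proposition}
\begin{proof}
The eigenvalue $\kappa_j\pm\delta^M(2+\cos\theta)$ has modulus at least $\delta^M/10$ unless $\delta\in I_j^\pm$ and $\chi=1$. The $\theta$-block is $-\Delta$. The $B$-block splits into two parts under the reflection $s\mapsto-s$.

The even part consists of pairs $(\xi,\dot\delta)$ with $\xi$ tangent to $S^5$. The corresponding variation of $\Phi$ descends to a variation of the holomorphic self-map $[x:\delta y]$ of $\mathbb{CP}^2$. So by (\ref{Identity}) the Hessian is at least $c\int(|\xi|^2+|\nabla\dot\delta|^2)$. Thus $J_q\ge\delta^{C_0}$ perpendicular to $e_1$.

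The odd part consists of sections $b\,\partial_s$, and $W=|\partial_s|_{g_0}^2=1+\delta^2/\sigma\in[1,2]$. The first order term of $u_q$ at infinity is the Jacobi field $e^{-t}\partial_s$, so $J_q\partial_s=-3\partial_s$. Hence the Hessian is $\int W(|\nabla b|^2-3b^2)$. Apart from $-3$, its eigenvalues are at least $12/2-3=3$.
\end{proof}

\begin{proposition}\label{Liouville}
If $\mathcal L_qU=0$ on $\mathbb R^6$ and $|U|+|\nabla U|=O(\rho^{-3})$, then $U=0$.
\end{proposition}
\begin{proof}
The decay justifies the integrations by parts below, and each block of the Hessian vanishes on $U$. In particular the $\theta$-component is zero.

Write the $w$-component as $b\,\partial_\psi+\xi$, and use $t=\ln\rho\in\mathbb R$ in this proof. The positive function $n=\psi_t$ solves $Dn=5(RR')'n$. So the Hessian of $\iota$ equals
\[\iint e^{4t}\Big(n^2\big|(b/n)_t\big|^2+R^2|\xi_t|^2+|\nabla b|^2-4RR'\,\nabla b\cdot\xi\Big)+\int e^{4t}R^2\,\mathrm{Hess}_{\rm id}(\xi)\,dt,\]
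where $\nabla$ is taken on $S^5$. By (\ref{Identity}) and $|R'|\le1$, the last three terms have nonnegative sum. The Hessians of $\eta$ and $\Phi$ are nonnegative too. So $b/n$ and $\xi$ are independent of $t$, and the $\delta$-component is constant. By the decay they all vanish.

By (\ref{Density}), the components $z_\pm$ solve $\Delta_{\mathbb R^6}z+\mathcal Vz=0$ with
\[\mathcal V=\frac2{|x|^2+\delta^2|y|^2+\delta^2\rho^2+2\delta^2}\mp\frac{\delta^M}4(2+\cos\theta)|d\iota|^2.\]
The Pohozaev identity gives $\int(2\mathcal V+\rho\partial_\rho\mathcal V)z^2=0$. Since $2\mathcal V+\rho\partial_\rho\mathcal V\ge(2\delta^2-9\delta^M)(1+\rho^2)^{-2}>0$, it follows that $z=0$.
\end{proof}

\section{Estimate for the linearized equation}

Let $q_0=(\delta_0,\pi/3)$, $\nu_0=\varepsilon\delta_0$ and $T=\lceil-2p\ln\nu_0\rceil$. A Lipschitz path $q(t)=(\delta(t),\theta(t))$ is called \emph{admissible} if
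\[q(t)=q_0\text{ for }t\le T,\qquad0<\delta\le\delta_0,\qquad|q'|\le\nu^{3p/4}.\]
Along a path, $\delta$ and $\nu$ are functions of $t$. Admissibility gives
\begin{equation}\label{Slow}
|(\ln\nu)'|\le\nu^{3p/4-1},\qquad e^{-t}\le\nu^{2p}\text{ for }t\ge T.
\end{equation}
Put $\mathcal L=\mathcal L_{q(t)}$. Put $\Pi=\Pi_{q(t)}$ for $t\ge T$ and $\Pi=0$ for $t<T$. This section proves the following lemma. It is essential that $C$ does not depend on $p$.

\begin{lemma}\label{Linear}
For each admissible path there is a linear operator $\mathcal G$ such that, if $0\le l\le p$ and $f$ is measurable with $|f|\le\nu^l$, then $\mathcal Gf\in W^{2,12}_{\rm loc}(\mathbb R^6)$ and
\[|\mathcal Gf|+|\nabla\mathcal Gf|\le\nu^{l-C},\qquad|\mathcal L\mathcal Gf-(1-\Pi)f|\le\nu^{l+3p/4-C}.\]
If the paths converge locally uniformly and such sections $f$ converge weak*, then the sections $\mathcal Gf$ converge in $C^1_{\rm loc}$.
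\end{lemma}

\begin{proof}
Step 1: Frozen coefficients. For an integer $i\ge T$, let $J_i,\Pi_i,\delta_i,\nu_i$ be the values at $t=i$, and let $\gamma=\delta_i^{M+1}$. Consider on $\mathbb R\times S^5$ the equation
\[(D-J_i)U_i=(1-\Pi_i)f\,1_{[i,i+1)}.\]
If $\lambda\in\mathbb R$, $|\lambda|\ge\gamma$ and $|\mathrm{Re}\,\mu|\le\gamma/20$, then $|\mu^2+4\mu-\lambda|\ge\gamma/2$. To see this, use the imaginary part when $|\mathrm{Im}\,\mu|\ge\gamma/4$ and the real part otherwise. By Proposition \ref{Gap} and the Fourier transform in $t$, there is a unique $L^2$ solution, and $\|e^{\gamma|t-i|/20}U_i\|_{L^2}\le\nu_i^{l-C}$. Interior estimates on balls of radius $\delta_i^{C_0}$ give
\[\|U_i\|_{W^{2,12}([t,t+1]\times S^5)}\le\nu_i^{l-C}e^{-\gamma|t-i|/20}.\]
This norm controls the $C^{1,1/2}$ norm.

Step 2: Summation. Let $\ell_i=\nu_i^{-M-2}$. Multiply $U_i$ by a fixed cut-off function of $(t-i)/\ell_i$, equal to $1$ for $|t-i|\le\ell_i/2$ and to $0$ for $|t-i|\ge\ell_i$. Since $\gamma\ell_i\ge1/\nu_i$, this creates an error smaller than $\nu_i^{2p}$. On the support, $\nu^{2p}$ varies by a bounded factor and $|q(t)-q(i)|\le\nu^{3p/4-C}$. Therefore $\Pi-\Pi_i$, and the first order operator $\mathcal L-(D-J_i)$, have size $\nu^{3p/4-C}$ at points of the support with $t\ge T$. At most $\nu^{-C}$ supports contain a given point.

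Let $U^\infty$ be the sum of these sections, cut off to zero between $t=2$ and $t=1$. It satisfies the first estimate everywhere and the second for $t\ge T$. Moreover
\[f^0=(f-\mathcal LU^\infty)1_{\{t<T\}}\quad\text{satisfies}\quad|f^0|\le\nu_0^{l-C}.\]

Step 3: The compact part. The coefficients of $\mathcal L_{q_0}$ converge exponentially to those of a translation invariant elliptic operator. By the theorem of Lockhart and McOwen \cite{LockhartMcOwen},
\[\mathcal L_{q_0}:e^{-c_0t}W^{2,12}\to e^{-c_0t}L^{12}\]
is Fredholm for all $c_0$ outside a discrete set. Fix such a $c_0\in(0,1/p)$. The operator is formally self-adjoint for $g_0$ and the measure $\hat\rho^{-2}\,dx\,dy$, which on the end is a multiple of $e^{4t}\,dt\,d\mathrm{vol}_{S^5}$. So its cokernel consists of Jacobi fields which are $O(\rho^{c_0-4})$ together with their derivatives. By Proposition \ref{Liouville}, it has a bounded right inverse on invariant sections, which does not depend on $\varepsilon$.

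Apply this inverse to $f^0$. Since $e^{c_0T}\le\nu_0^{-3}$, the result is bounded in $C^1$ by $\nu_0^{l-C}e^{-c_0t}$. Cut it off between $t=1/\nu_0$ and $t=2/\nu_0$ to get $U^0$. As in Step 2, $|\mathcal LU^0-f^0|\le\nu^{l+3p/4-C}$. Set $\mathcal Gf=U^\infty+U^0$.

Only finitely many terms contribute on a compact set. Their continuous dependence follows from the uniqueness in Step 1, the boundedness of the inverse in Step 3, and the compact embedding $W^{2,12}\subset C^1$.
\end{proof}

\section{Calculation of obstruction term}

For $q=(\delta,\theta)$ and $\zeta\in\mathbb R$, with $\zeta=0$ outside the windows, define
\[Q(q,\zeta)=\frac1G\Big(-\frac{p\nu^p}\delta+\frac12\kappa_\delta\zeta^2\Big)e_1+\frac12\kappa_\theta\zeta^2e_2+\kappa\zeta\varphi.\]
Here $\kappa_\delta$ and $\kappa_\theta=\mp\delta^M\sin\theta$ are partial derivatives. The next lemma identifies $Q$ as the obstruction term.

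\begin{lemma}\label{Obstruction}
If $|\zeta|\le\nu^{p/2-C}$, then $\mathcal S=\mathcal T(U_q+\zeta\varphi)+Q(q,\zeta)$ satisfies, with a larger $C$,
\[|\mathcal S|\le\nu^{p-C},\qquad|\Pi_q\mathcal S|\le\nu^{3p/2-C}.\]
\end{lemma}
\begin{proof}
Let $z=\zeta\varphi$. The metric is even in $z$, and $U_q$ is harmonic for $g_0$. So the $z$-component of $\mathcal T(U_q+z)$ is $-J_qz+O(\nu^{3p/2-C})$, where $J_qz=\kappa\zeta\varphi$, and the other components are $O(\nu^{p-C})$. It remains to find the products with $e_1$ and $e_2$.

The energy of the link is
\[E(q,z)=\frac12\int_{S^5}\big(4e^{a_1}+e^{a_2}|d[x:\delta y]|^2+|\nabla z|^2\big).\]
The integral $\int|d[x:\delta y]|^2$ does not depend on $\delta$, because these maps are all harmonic. Hence
\[E(q,z)=\mathrm{const}-\nu^p+\tfrac12\langle H_+z_+,z_+\rangle+\tfrac12\langle H_-z_-,z_-\rangle+O(\nu^{2p-C}).\]
The remainder obeys the same bound after differentiation in $q$ with $z$ fixed. Since the derivative of a simple eigenvalue is $\langle(\partial_qH_\pm)\varphi_j,\varphi_j\rangle$,
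\[\partial_\delta E=-\frac{p\nu^p}\delta+\frac12\kappa_\delta\zeta^2+O(\nu^{2p-C}),\qquad\partial_\theta E=\frac12\kappa_\theta\zeta^2+O(\nu^{2p-C}).\]
By the first variation formula, these are minus the $g$-products of $\mathcal T(U_q+z)$ with $e_1$ and $e_2$. Passing to $\langle\cdot,\cdot\rangle$ changes the metric by $O(\nu^{p-C})$ and involves only the components of $\mathcal T$ of size $\nu^{p-C}$. So it adds another $O(\nu^{2p-C})$.
\end{proof}

\section{Solution of the reduced equation}

Given a section $F$ with $|F|\le1$, put $f=\nu^{5p/4}F$ and let $\lambda_1,\lambda_2,\lambda_3$ be the coefficients of $\Pi_qf$. They are smooth in $q$ and measurable in $t$, with $|\lambda_1|+|\lambda_2|\le\nu^{5p/4-C}$ and $|\lambda_3|\le\nu^{5p/4}$. The reduced equation for $t\ge T$ is
\begin{equation}\label{Reduced}
\left\{\begin{array}{l}
4\delta'=G^{-1}(-p\nu^p/\delta+\frac12\kappa_\delta\zeta^2)+\lambda_1,\\[2pt]
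4\theta'=\frac12\kappa_\theta\zeta^2+\lambda_2,\\[2pt]
4Z'=\kappa Z+\lambda_3,\qquad\zeta=\tilde\chi Z.
\end{array}\right.
\end{equation}
The function $Z$ is defined only while $\delta$ is in a window, and $\zeta=0$ otherwise.

The desired solution waits near a saddle point, so a part of it has to be found backwards in time. An auxiliary function $h$ separates the two directions. For a small absolute constant $h_0$ fixed below, let
\[\mathcal K=\{(F,h):|F|\le1\text{ on }\mathbb R^6,\ |h|\le h_0\text{ on }[T,\infty)\}.\]
With the weak* topology of $L^\infty$, it is convex, compact and metrizable.

\begin{lemma}\label{Path}
To each $(F,h)\in\mathcal K$ one can assign an admissible path $q$, a function $Z$ which is Lipschitz in each window, and a function $h^*$ with $|h^*|\le h_0$, such that:

(1) As $t\to\infty$, $\delta\to0$ and the limit set of $\theta$ is $[\pi/3,2\pi/3]$.

(2) $|Z|\le\nu^{p/2-C}$, $|q'|+|Z'|\le\nu^{p-C}$ and $|\kappa Z'|\le C_0\delta^M\nu^{5p/4}$.

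(3) If $h^*=h$, then (\ref{Reduced}) holds.

(4) The times of entering and leaving each window depend continuously on $(F,h)$. So do $q$ and $Z$, locally uniformly, and $h^*$, in the weak* topology.
\end{lemma}

\begin{proof}
Step 1: Between the windows. Starting from $q(T)=q_0$, solve the first two equations with $\zeta=0$, and put $h^*=0$. Then $\delta'\le-\nu^{p+C}$ and $|\theta'|\le|\delta'|$. So the path reaches the upper end of the next window in finite time.

Step 2: Rescaling in a window. Consider $I_j^\pm$ and put $d=d_j$. Define the constants
\[\alpha=\frac{p\nu^p\kappa_j'}{\delta G},\qquad\beta=\frac{(\kappa_j')^2}{2G},\qquad\epsilon_1=\frac{\nu^{5p/4}\sqrt\beta}{\alpha}\qquad\text{at }\delta=d.\]
Then $\nu^{p+C}\le\alpha\le\nu^{p-C}$, $d^{C_0}\le\beta\le d^{-C_0}$ and $\epsilon_1\le\nu^{p/4-C}\le d$. Put
\[X=-\kappa/\sqrt\alpha,\qquad Y=Z\sqrt{\beta/\alpha},\qquad\tau=\sqrt\alpha\,t/4,\]
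and let a dot denote $d/d\tau$.

The window lies within $d^{M-2}$ of $d$. So for large $M$, the functions $G$, $\nu^p/\delta$ and $\kappa_\delta$ agree on it with $G(d)$, $\varepsilon^pd^{p-1}$ and $\kappa_j'(d)$ up to factors $1+O(d)$, and $\kappa_\theta^2\le d\beta$. If $\zeta^2$ is replaced by $(\alpha/\beta)\Xi$ for a bounded function $\Xi$, the first two equations of (\ref{Reduced}) imply
\begin{align}
\dot X&=1-\Xi+e_X,\qquad|e_X|\le C_0d,\label{Xeq}\\
4\theta'&=\mp\frac{\alpha\delta^M}{2\beta}\big(\Xi\sin\theta+O(d)\big),\label{Thetaeq}
\end{align}
and $\delta'<0$ whenever $\Xi\le1/2$. The third equation becomes
\begin{equation}\label{Yeq}
\dot Y=-XY+e_Y,\qquad e_Y=\lambda_3\sqrt\beta/\alpha,\qquad|e_Y|\le2\epsilon_1.
\end{equation}
Where $\tilde\chi\ne1$, one has $|X|\ge cd^M/\sqrt\alpha\ge1/d$. At the upper end of the window $X<0$, and at the lower end $X>0$.

Step 3: The model system $\dot X=1-Y^2$, $\dot Y=-XY$. It has a saddle at $(0,1)$. The function
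\[\Lambda(Y)=\mathrm{sign}(Y-1)\sqrt{Y^2-1-2\ln Y}\]
is an increasing diffeomorphism from $(0,\infty)$ to $\mathbb R$, and $\Lambda\Lambda'=Y-1/Y$. Its inverse $\Gamma$ satisfies
\begin{equation}\label{Separatrix}
\Gamma(0)=1,\qquad\Gamma'(1-\Gamma^2)=-X\Gamma,\qquad\Gamma+\Gamma'\le C_0e^{-2|X|}\text{ for }X\le1.
\end{equation}
Put $\langle X\rangle=1+|X|$. Choose $X_0\in(0,1)$ so small that $3/4\le\Gamma^2\le2$ on $[-X_0,X_0]$ and $-X+2\Gamma\Gamma'\ge2c\langle X\rangle$ for $X\le X_0$. Choose $h_0\le1/10$ with $|1-\Gamma(\pm X_0)^2|\ge2h_0$. Choose $v_0\in(0,h_0/5]$ with $v_0\Gamma'\le c$ for $X\le X_0$.

For the model system, $X_\pm=X\pm\Lambda(Y)$ satisfy $\dot X_\pm=\mp Y\Lambda'(Y)X_\pm$. Start on the arc
\begin{equation}\label{Arc}
|X|\le X_0,\qquad Y=\Gamma(X)-v_0.
\end{equation}
Then $X_-$ is positive and increasing, while $|X_+|$ does not increase. If $X_-$ stayed bounded, $Y\Lambda'(Y)$ would be bounded below, which is a contradiction. So $X\to\infty$ and $Y\to0$. The open set $\{X>5,\ 0<Y<1/4\}$ is forward invariant. By compactness, all solutions starting on (\ref{Arc}) are in it after a fixed time $\tau_0$.

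Step 4: Waiting. From the time of entrance, solve the first two equations with $\Xi=\Gamma(X)^2+h$. Stop at the first time $\tau_*$ when $\theta=2\pi/3$ in $I_j^-$, or $\theta=\pi/3$ in $I_j^+$. Inductively, $\theta$ is close to the other one of these two values at the entrance.

By (\ref{Xeq}), $\dot X\ge h_0/2$ for $X\le-X_0$, $\dot X\in[1/2,2]$ for $X\le-4$, and the interval $[-X_0,X_0]$ is forward invariant. It is reached after a $t$-time at most $C_0d^M/\alpha$. By (\ref{Thetaeq}), $\theta$ changes by at most $C_0d^{2M}/\beta\le d$ during this time. Afterwards $\Xi\ge1/2$, so $\theta$ moves toward the stopping value at a speed bounded below. Hence $\tau_*$ is finite and $|X(\tau_*)|\le X_0$.

Along the path just constructed, solve backwards
\[\dot v=-Xv+\Gamma'\big(\tilde\chi^2(\Gamma+v)^2-\Gamma^2-e_X\big)+e_Y,\qquad v(\tau_*)=-v_0.\]
Define $Y=\Gamma(X)+v$ and $h^*=\tilde\chi^2Y^2-\Gamma^2$. By (\ref{Xeq}) and (\ref{Separatrix}),
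\begin{equation}\label{Defect}
\dot Y=-XY+e_Y+\Gamma'(h^*-h).
\end{equation}
While $|v|\le v_0$, the equation for $v$ has the form $\dot v=\omega v+e$, where
\[\omega=-X+\Gamma'(2\Gamma+v)\ge c\langle X\rangle,\qquad|e|\le C_0(de^{-|X|}+\epsilon_1).\]
So $|v|\le v_0$ is preserved backwards in time, and therefore $|h^*|\le h_0$. For $X\le-4$ one has $\omega\ge|X|/2$. There the function $m=K(X^{-2}+\epsilon_1|X|^{-1})$ satisfies $|\dot m|\le4m/|X|$, so $\omega m>|\dot m|+|e|$ for a large absolute constant $K$. Hence $|v|\le m$ is also preserved backwards. In conclusion,
\begin{equation}\label{Ybound}
|Y|\le C_0(\langle X\rangle^{-2}+\epsilon_1\langle X\rangle^{-1}).
\end{equation}

Step 5: Leaving. After $\tau_*$, solve the full system (\ref{Reduced}) forwards, so that $\Xi=\tilde\chi^2Y^2$, and put $h^*=0$. The initial point is on (\ref{Arc}) and the errors are $O(d)$. So $X>4$ and $|Y|<1/2$ at time $\tau_*+\tau_0$. By (\ref{Xeq}) and (\ref{Yeq}), these inequalities persist and $\dot X\in[1/2,2]$. The same barrier $m$, now used forwards, gives (\ref{Ybound}). The path leaves through the lower end of the window after a $t$-time at most $C_0d^M/\alpha$, during which $\theta$ changes by at most $d$. Then return to Step 1.

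Step 6: Conclusion. Between a stopping time in $I_j^\pm$ and the next arrival in $[-X_0,X_0]$, $\theta$ changes by at most $C_0d_j$. This closes the induction in Step 4.

By (\ref{Yeq}), (\ref{Defect}) and (\ref{Ybound}), $|\dot Y|\le C_0(\langle X\rangle^{-1}+\epsilon_1)$. Since $Z'=\alpha\dot Y/(4\sqrt\beta)$ and $|\kappa|=\sqrt\alpha|X|\le3\delta^M$,
\[|\kappa Z'|\le C_0(\alpha^{3/2}\beta^{-1/2}+\delta^M\nu^{5p/4})\le C_0\delta^M\nu^{5p/4}.\]
The other bounds in (2) are immediate, and they show that the path is admissible when $p$ is large. By (\ref{Slow}), $\delta$ cannot tend to $0$ in finite time. So the path is defined for all $t$ and passes through all later windows, and (1) follows.

If $h^*=h$, then $\Xi=\tilde\chi^2Y^2$ in Step 4, and (\ref{Defect}) is (\ref{Yeq}). This proves (3).

A bounded time interval meets finitely many stages. In each stage the equations are Lipschitz in the unknowns and affine in $(F,h)$. By the Arzel\`a--Ascoli theorem and uniqueness, their solutions converge uniformly when $(F,h)$ converges weak*. Each stage ends when $\delta$ or $\theta$ crosses a fixed value at a speed bounded away from zero, so its final time converges too. Finally, $h^*$ converges boundedly almost everywhere. This proves (4).
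\end{proof}

\section{Proof of Main Theorem}

The goal is to find $(F,h)\in\mathcal K$ for which the previous sections produce a solution of $\mathcal E(U)=0$.

Given $(F,h)$, take the path of Lemma \ref{Path}. Put $f=\nu^{5p/4}F$ and
\[\tilde U(t)=U_{q(t)}+\zeta(t)\varphi,\qquad\bar U(t)=4\int_0^\infty e^{-4\tau}\tilde U(t-\tau)\,d\tau.\]
Both equal $U_{q_0}$ for $t\le T$. The averaging turns the first order equation (\ref{Reduced}) into a second order one, because
\begin{equation}\label{Average}
D\bar U=4\tilde U_t,\qquad\bar U-\tilde U=-\tfrac14\bar U_t=-\int_0^\infty e^{-4\tau}\tilde U_t(t-\tau)\,d\tau.
\end{equation}
By (\ref{Slow}), $\nu(t-\tau)^{2p}\le e^\tau\nu(t)^{2p}$. So Lemma \ref{Path} shows that $\bar U-\tilde U$ and its gradient on $S^5$ are $O(\nu^{p-C})$.

Let $\mathcal S=\mathcal T(\tilde U)+Q(q,\zeta)$ for $t\ge T$, and $\mathcal S=\mathcal E(U_{q_0})$ for $t<T$. Then $|\mathcal S|\le\nu^{p-C}$. Define
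\[U=\bar U+\mathcal G(f-\mathcal S).\]
By Lemma \ref{Linear}, the second term is $O(\nu^{p-C})$ in $C^1$. Next put
\[r_1=4Z\delta'\,\partial_\delta(\tilde\chi\varphi),\qquad\mathcal A=(4\tilde U_t-Q-\Pi f-r_1)1_{\{t\ge T\}}.\]
Then $\|r_1\|_{C^2(S^5)}\le\nu^{3p/2-C}$. Since $\tilde\chi\chi=\chi$, equation (\ref{Reduced}) implies $\mathcal A=0$. Define $r$ by
\begin{equation}\label{Remainder}
\mathcal E(U)=\mathcal A+f+r.
\end{equation}
The claim is that
\begin{equation}\label{Claim}
|r|\le\nu^{5p/4}\quad\text{for every }(F,h)\in\mathcal K.
\end{equation}

For $t<T$, Taylor expansion gives $\mathcal E(U)=\mathcal S+\mathcal L\mathcal G(f-\mathcal S)+O(\nu^{2p-C})$. So $r=O(\nu^{7p/4-C})$ by Lemma \ref{Linear}.

For $t\ge T$, the last two terms of (\ref{Equation}) are $O(\nu^{2p-C})$. The linearization of $\mathcal T$ at $\tilde U$ differs from $-J_q$ by a first order operator of size $\nu^{p/2-C}$. Hence
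\[\mathcal T(U)=\mathcal S-Q-J_q(U-\tilde U)+O(\nu^{3p/2-C}).\]
Together with (\ref{Average}) and Lemma \ref{Linear}, this gives
\[r=r_1+\Pi\mathcal S-J_q(\bar U-\tilde U)+O(\nu^{3p/2-C}).\]
The first term is $O(\nu^{3p/2-C})$, and so is the second by Lemma \ref{Obstruction}. For the third, $J_qe_1=J_qe_2=0$ gives
\[J_{q(t)}\tilde U_t(t)=\tilde\chi\kappa Z'\varphi+\tfrac14J_qr_1=O(\delta^{M-C_0}\nu^{5p/4}+\nu^{3p/2-C}).\]
On the $z$-components, $J_{q(t)}-J_{q(t-\tau)}$ is multiplication by a function of size $\tau e^\tau\nu^{p-C}$. So by (\ref{Average}) the same bound holds for $J_q(\bar U-\tilde U)$. Thus
\[|r|\le\delta^{M-C_0}\nu^{5p/4}+\nu^{3p/2-C}.\]
This proves (\ref{Claim}) when $M>C_0+1$ and $p/4>C+1$.

Therefore
\[(F,h)\mapsto(-\nu^{-5p/4}r,\,h^*)\]
maps $\mathcal K$ to itself. To check continuity, let $(F,h)$ converge in $\mathcal K$. By Lemmas \ref{Path} and \ref{Linear}, $\tilde U$ converges locally uniformly, $U$ converges in $C^1_{\rm loc}$, and $f,\delta',\tilde U_t$ converge weak*. Since $\mathcal E$ is semilinear, (\ref{Remainder}) shows that $r$ converges as a distribution. By (\ref{Claim}), $\nu^{-5p/4}r$ converges weak*.

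The Schauder--Tychonoff theorem now gives a fixed point. There $h^*=h$, so $\mathcal A=0$, and $f=-r$. Hence $\mathcal E(U)=0$. Since $U\in W^{2,12}_{\rm loc}$, elliptic regularity shows that it represents a smooth harmonic map $u:\mathbb R^6\to N$.

At each point, $U$ and $\nabla U$ differ by $O(\nu^{p/2-C})$ from the values for the constant section $U_q$ with $q=q(t)$. The coefficients of $g$ and their derivatives are bounded by $\delta^{-C_0}$. So $\hat\rho|du|\le2\hat\rho|du_q|+1$, and $|x||du|$ is bounded by (\ref{Density}). The function $|x|^{-2}$ is locally integrable and homogeneous of degree $-2$, so the normalized energy is bounded. This proves (1).

Let $R_i\to\infty$ and pass to a subsequence with $\theta(\ln R_i)\to\theta$. Since $\delta\to0$ and $q'\to0$, the maps $u(R_i\,\cdot)$ converge in $C^1_{\rm loc}(\{x\ne0\})$ to
\[u_\theta(x,y)=\big((x,y,0)/\rho,\ 0,\ [x:0:0],\ (\theta,0,0)\big)\in P\times T^2\times\mathbb{CP}^3\times T^3.\]
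By (1) and dominated convergence, the convergence is strong in $W^{1,2}_{\rm loc}(\mathbb R^6)$. By Lemma \ref{Path}, the values of $\theta$ which occur are exactly those in $[\pi/3,2\pi/3]$. Different values give maps with disjoint images. This proves (2) and (3), and completes the proof of Theorem \ref{Main}.\qed

\end{document}
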